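\documentclass{report}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{defn}{Definition}
\newtheorem{conj}{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Gen}{\mathfrak{S}}
\newcommand{\CF}{\widehat{\operatorname{CF}}}
\newcommand{\HFK}{\widehat{\operatorname{HFK}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\title{Heegaard Floer generators and hyperbolic volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Heegaard Floer chain complex is exponentially large in the hyperbolic volume. If $\HH$ is any Heegaard diagram for a closed, oriented, irreducible 3-manifold $Y$, then
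$$\vol(Y)\le 161\,\log\rank\CF(\HH).$$
The same inequality holds for knot and link Floer complexes. For hyperbolic manifolds with injectivity radius bounded below, it follows that the logarithm of Ozsv\'ath and Szab\'o's simultaneous trajectory number is comparable to the volume. For irreducible strong $L$-spaces, it follows that the volume is at most $161\log|H_1(Y;\Z)|$.

In Chapter 2, we bound the Fuglede--Kadison determinant of a matrix over a group ring by a fixed power of a permanent, independently of the size of the matrix. In Chapter 3, we apply this bound to the Fox matrix of a Heegaard diagram and use $L^2$-torsion to recover the volume.
\end{abstract}

\chapter{Introduction and statements of main results}

A self-indexing Morse function on a closed, oriented 3-manifold $Y$, with one minimum and one maximum, is recorded by a Heegaard diagram $\HH=(\Sigma,\bm\alpha,\bm\beta)$. Two rather different objects can be read from the diagram. One is a presentation of $\pi_1(Y)$, and with it, by geometrization and rigidity, the geometry of an aspherical $Y$. The other is the Heegaard Floer complex $\CF(\HH)$. It is a long-standing problem to understand what the second object knows about the first; see \cite{LinLip} for progress by spectral methods on individual hyperbolic manifolds.

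Levine and Lewallen \cite{LL}, \cite[Chapter 4]{Lew} proposed comparing the two at the chain level. They observed that the generators of $\CF(\HH)$ are the terms in the expansion of a determinant attached to the presentation. From this they showed that $\pi_1(Y)$ is not left-orderable when all the terms have the same sign. Here we expand the same determinant over the group ring. We make no assumption on signs, and we find that the number of terms controls the hyperbolic volume.

\begin{defn}[generators, simultaneous trajectory number]
Let $\HH$ have curves $\alpha_1,\dots,\alpha_g$ and $\beta_1,\dots,\beta_g$. A \textbf{generator} is a set of $g$ intersection points, one on each $\alpha$ curve and one on each $\beta$ curve. We write $\Gen(\HH)$ for the set of generators, so that
$$\rank\CF(\HH)=|\Gen(\HH)|=\per\big(|\alpha_i\cap\beta_j|\big),$$
where $\per$ denotes the permanent. The \textbf{simultaneous trajectory number} $M(Y)$ is the minimum of $|\Gen(\HH)|$ over all diagrams for $Y$.
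\end{defn}

Ozsv\'ath and Szab\'o introduced $M(Y)$ for rational homology spheres in \cite{OS}. We use the same definition in general. We never assume that a diagram is admissible, so our lower bounds apply in particular to admissible diagrams. For an irreducible manifold $Y$, closed or with toroidal boundary, $\vol(Y)$ denotes the total volume of the hyperbolic pieces in its geometric decomposition. All manifolds are connected, and logarithms are natural unless a base is shown.

\begin{theorem}[main theorem, closed manifolds]\label{closed}
Let $Y$ be a closed, oriented, irreducible 3-manifold. Every Heegaard diagram $\HH$ for $Y$ satisfies
$$|\Gen(\HH)|\ \ge\ e^{\vol(Y)/161}.$$
\end{theorem}

\begin{theorem}[main theorem, knots and links]\label{links}
Let $L$ be a link in a closed, oriented 3-manifold, whose exterior $X$ is irreducible and has incompressible boundary. Every multi-pointed Heegaard diagram $\HH$ for $L$ satisfies
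$$|\Gen(\HH)|\ \ge\ e^{\vol(X)/161}.$$
\end{theorem}

The closest earlier results that we know are the following. If $M(Y)=1$ and $Y$ is a homology sphere, then $Y\cong S^3$; a proof due to Greene appears in \cite{LL}. Greene and Levine \cite{GL} extended this by showing that only finitely many rational homology spheres have $M(Y)$ below a given bound. Cooper \cite{Cooper} bounded the volume by $\pi$ times the length of any presentation, which gives a bound linear in the number of intersection points of $\HH$. A logarithmic bound is known for alternating links, whose Kauffman state diagrams have $\det(L)$ generators: Stoimenow \cite{Sto} proved that $\det(L)$ grows at least exponentially in the volume, following experiments of Dunfield. In the opposite direction, Liu \cite{Liu} used Heegaard diagrams with few generators to bound the entropy of a monodromy in terms of volume and systole.

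The exponential rate in Theorem \ref{closed} is the correct one. Together with a standard upper bound, it identifies the size of $M(Y)$ for thick hyperbolic manifolds.

\begin{corollary}[growth of the simultaneous trajectory number]\label{thick}
For each $\epsilon>0$ there is a constant $C(\epsilon)$ such that every closed, oriented, hyperbolic 3-manifold $Y$ with injectivity radius at least $\epsilon$ satisfies
$$\tfrac1{161}\vol(Y)\ \le\ \log M(Y)\ \le\ C(\epsilon)\vol(Y).$$
\end{corollary}

When the differential vanishes, the theorems become statements about Floer homology itself. This happens for both families studied in \cite[Chapters 2 and 4]{Lew}. The first family consists of the \textbf{strong $L$-spaces}, the rational homology spheres with $M(Y)=|H_1(Y;\Z)|$.

\begin{corollary}[strong $L$-spaces]\label{strong}
An irreducible strong $L$-space $Y$ has $\vol(Y)\le161\log|H_1(Y;\Z)|$, and its Heegaard genus is at most $\log_2|H_1(Y;\Z)|$.
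\end{corollary}

Double covers of $S^3$ branched along non-split alternating links are strong $L$-spaces \cite{Greene}, and Greene and Levine \cite{GL} ask whether there are any others. We do not answer their question. Corollary \ref{strong} shows that any further irreducible examples obey a volume--determinant inequality of the kind known for alternating links.

The second family consists of the $(1,1)$ knots. For these Lewallen proved that $\HFK(K)\otimes\C$ has the same rank as his symplectic instanton homology $\mathcal S(K)\otimes\C$, so the next bound applies to both invariants.

\begin{corollary}[$(1,1)$ knots]\label{oneone}
Every $(1,1)$ knot $K\subset S^3$ satisfies $\vol(S^3\smallsetminus K)\le6\pi\log\rank\HFK(K)$.
\end{corollary}

The link between volume and Heegaard diagrams comes from L\"uck and Schick \cite{LS}. Their theorem expresses $e^{\vol/6\pi}$ as the Fuglede--Kadison determinant $\Delta$ of a matrix over $\Z[\pi_1]$. An ordinary determinant is bounded by the corresponding permanent, by the triangle inequality. The Fuglede--Kadison determinant has no expansion over permutations, and Hadamard's inequality is not a substitute. For example, take a cycle of length $2n$ and add two vertices, one joined to the even vertices and one to the odd vertices. This bipartite graph has only $n^2$ perfect matchings, while Hadamard's bound exceeds $3^{n/2}$. Most of our work goes into the following replacement.

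\begin{theorem}[determinants and permanents]\label{det}
Let $\NN$ be a von Neumann algebra with a faithful normal tracial state. Let $A$ be an $n\times n$ matrix over $\NN$ whose $(i,j)$ entry is a sum of $m_{ij}$ unitaries. Then
$$\Delta(A)\ \le\ \per(m)^{\kappa},\qquad\text{where }\ \kappa=2+\frac{2}{1-\log2}<8.52 .$$
\end{theorem}

The constant in the main theorems comes from $6\pi\kappa<161$, and we do not believe it is optimal. The alternating links of Champanerkar, Kofman and Purcell \cite{CKP} show that the constant in Theorem \ref{links} cannot be less than $2\pi$. We expect the following, which would replace $161$ by $6\pi$, but we have not proved it.

\begin{conj}
Theorem \ref{det} holds with $\kappa=1$.
\end{conj}

\chapter{Determinants and permanents}

In this chapter, we prove Theorem \ref{det}. We convert the matrix into a directed graph and assign lengths to the vertices. In \S\ref{upper}, we bound the determinant from above by the total length, provided that the lengths are large enough. In \S\ref{lower}, we find such lengths whose total is bounded by the logarithm of the permanent.

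\section{The Fuglede--Kadison determinant}

Let $\tau$ be the trace on $\NN$. For an $n\times n$ matrix $T$ over $\NN$, put $\Tr T=\sum_i\tau(T_{ii})$.

\begin{defn}[Fuglede--Kadison determinant]
The \textbf{Fuglede--Kadison determinant} of $T$ is the decreasing limit
$$\Delta(T)=\lim_{\epsilon\downarrow0}\ \exp\Big(\tfrac12\Tr\log(T^*T+\epsilon)\Big).$$
\end{defn}

We need the following standard properties \cite{FK}, \cite[\S3.2]{Luck}.
\begin{enumerate}
\item[(D1)] $\Delta(ST)=\Delta(S)\Delta(T)$. Unitaries have determinant $1$, and $\Delta(\diag(z_1,\dots,z_n))=\prod|z_i|$ for $z_i\in\C$.
\item[(D2)] $\Delta(T)\le\|T\|^n$, and $\Delta(T)=0$ if $T$ has a nonzero kernel.
\item[(D3)] If $T$ has spectral radius less than $1$, then
$$\log\Delta(1+T)=\operatorname{Re}\sum_{k\ge1}\frac{(-1)^{k-1}}{k}\Tr(T^k).$$
\end{enumerate}

We also need subharmonicity, which goes back to Brown \cite{Brown}. We recall the computation.

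\begin{lemma}\label{sub}
Let $T(z)=T_0+zE$ and $\epsilon>0$. Then $z\mapsto\Tr\log(T(z)^*T(z)+\epsilon)$ is subharmonic on $\C$.
\end{lemma}

\begin{proof}
Put $R=(T^*T+\epsilon)^{-1}$. The function is smooth, and its $z$-derivative is $\Tr(RT^*E)$. Differentiating in $\bar z$ gives
$$\Tr\big(RE^*(1-TRT^*)E\big)=\epsilon\,\Tr\big(RE^*(TT^*+\epsilon)^{-1}E\big)\ge0.\qedhere$$
\end{proof}

\section{Length functions and an upper bound for the determinant}\label{upper}

Let $D$ be a finite directed graph with vertex set $V$; loops and parallel edges are allowed. Let $a_{uv}$ be the number of edges from $u$ to $v$. A \textbf{closed walk} $\gamma$ is a nonempty sequence of consecutive edges that ends at its starting vertex. The starting vertex is part of the data, and $|\gamma|$ is the number of edges. An \textbf{excursion} at $v$ is a closed walk that starts at $v$ and returns there only at the end. A \textbf{cycle} is a closed walk that repeats no vertex, considered up to rotation.

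Given $\ell:V\to[0,\infty)$, let $|\ell|=\sum_v\ell(v)$. Let $\ell(\gamma)$ be the sum of $\ell$ over the initial vertices of the edges of $\gamma$, with multiplicity. Let $W_\ell$ be the matrix with entries $e^{-\ell(u)}a_{uv}$.

\begin{defn}[long function]
The function $\ell$ is \textbf{long} if
\begin{enumerate}
\item[(L1)] $\ell(\gamma)\ge\log2$ for every closed walk $\gamma$, and
\item[(L2)] for each vertex $v$, the sum of $e^{-\ell(\gamma)}$ over all excursions $\gamma$ at $v$ is at most $1$.
\end{enumerate}
\end{defn}

\begin{proposition}\label{upperprop}
Attach a unitary $U_e\in\NN$ to each edge $e$ of $D$, and let $B_{uv}$ be the sum of the $U_e$ over the edges from $u$ to $v$. If $\ell$ is long, then
$$\log\Delta(1+B)\le2|\ell|.$$
\end{proposition}

\begin{proof}
We may add a constant $\delta>0$ to $\ell$ and let $\delta\to0$ at the end. So we assume that $\ell>0$ and that each sum in (L2) is strictly less than $1$. Every closed walk at $v$ is uniquely a concatenation of excursions at $v$. Hence
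$$\sum_{k\ge1}\operatorname{tr}(W_\ell^k)=\sum_\gamma e^{-\ell(\gamma)}<\infty,$$
and by Perron--Frobenius theory the spectral radius of $W_\ell$ is less than $1$.

\medskip\noindent\textbf{Step 1: averaging over a torus.}
For $z\in\C^V$, let $f(z)=\log\Delta(\diag(z)+B)$. We wish to bound $f(1,\dots,1)$. Let $\omega_v$ be harmonic measure on the circle $|z_v|=e^{\ell(v)}$, as seen from the interior point $1$, and let $\omega=\prod_v\omega_v$. Apply Lemma \ref{sub} in each variable in turn, and let $\epsilon\downarrow0$ using monotone convergence. This gives
\begin{equation}\label{mean}
\log\Delta(1+B)\le\int f\,d\omega .
\end{equation}

Let $z$ lie in the support of $\omega$, and put $T=\diag(z)^{-1}B$. Then $\|(T^k)_{uv}\|\le(W_\ell^k)_{uv}$, so $T$ has spectral radius less than $1$. For a closed walk $\gamma$, let $U_\gamma$ be the ordered product of its unitaries, and let $n_v(\gamma)$ be the number of its edges leaving $v$. By (D1) and (D3),
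$$f(z)=|\ell|+\operatorname{Re}\sum_\gamma\frac{(-1)^{|\gamma|-1}}{|\gamma|}\,\tau(U_\gamma)\prod_vz_v^{-n_v(\gamma)},$$
and the series converges absolutely and uniformly.

On the $v$th circle we have $z_v^{-n}=e^{-2n\ell(v)}\bar z_v^{\,n}$. The function $\bar z_v^{\,n}$ is harmonic and takes the value $1$ at the point $1$. Therefore $\int z_v^{-n}\,d\omega_v=e^{-2n\ell(v)}$. Since $|\tau(U_\gamma)|\le1$, inequality \eqref{mean} gives
\begin{equation}\label{loops}
\log\Delta(1+B)\le|\ell|+\sum_\gamma\frac{e^{-2\ell(\gamma)}}{|\gamma|}.
\end{equation}

\medskip\noindent\textbf{Step 2: summing over closed walks.}
Let $s(\gamma)$ be the starting vertex of $\gamma$. The average of $\ell(s(\gamma))/\ell(\gamma)$ over the $|\gamma|$ rotations of $\gamma$ is $1/|\gamma|$. The sum in \eqref{loops} therefore equals
$$\sum_v\ell(v)\sum_{s(\gamma)=v}\frac{e^{-2\ell(\gamma)}}{\ell(\gamma)}.$$
If $\gamma$ consists of $j$ excursions at $v$, then $\ell(\gamma)\ge j\log2$ by (L1), so
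$$\frac{e^{-2\ell(\gamma)}}{\ell(\gamma)}\le\frac{2^{-j}}{j\log2}\,e^{-\ell(\gamma)}.$$
By (L2), the sum of $e^{-\ell(\gamma)}$ over all such $\gamma$ is at most $1$. The inner sum is thus at most $\sum_{j\ge1}2^{-j}/(j\log2)=1$. So the sum in \eqref{loops} is at most $|\ell|$.
\end{proof}

\section{Entropy and a lower bound for the permanent}\label{lower}

Let $Z(D)=\per(1+a)$. This is the number of collections of vertex-disjoint cycles in $D$, including the empty collection. Equivalently, it is the number of perfect matchings in the following bipartite graph $G_D$. There is a row vertex and a column vertex for each $v\in V$, joined by a \textbf{diagonal} edge. There is also an edge from row $u$ to column $v$ for each edge $u\to v$ of $D$.

Put $\psi(x)=-(1-x)\log(1-x)$ on $[0,1]$, with the convention $0\log0=0$. We use Gurvits's form of Schrijver's permanent inequality.

\begin{theorem}[Schrijver \cite{Sch}, Gurvits \cite{Gur}]\label{gurvits}
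Let $m$ be a nonnegative square matrix, and let $\theta$ be a doubly stochastic matrix that vanishes wherever $m$ does. Then
$$\log\per(m)\ge\sum_{i,j}\Big(\theta_{ij}\log\frac{m_{ij}}{\theta_{ij}}-\psi(\theta_{ij})\Big).$$
\end{theorem}

We restate this for a bipartite graph $G$ which may have parallel edges. Suppose that the edges carry weights $\theta_e\ge0$ whose sum at every vertex is $1$. Then
\begin{equation}\label{bethe}
\log\#\{\text{perfect matchings of }G\}\ \ge\ \sum_e\big(-\theta_e\log\theta_e-\psi(\theta_e)\big).
\end{equation}
To see this, consider $m_{ij}$ parallel edges of total weight $\theta_{ij}$. Jensen's inequality gives $-\sum\theta_e\log\theta_e\le\theta_{ij}\log(m_{ij}/\theta_{ij})$. Also $\sum\psi(\theta_e)\ge\psi(\theta_{ij})$, because $\psi$ is concave and $\psi(0)=0$. So \eqref{bethe} follows from Theorem \ref{gurvits}.

\begin{lemma}\label{local}
Let $(p_e)$ be a finite probability vector with positive entries and entropy $H=-\sum p_e\log p_e$. For $0\le t\le\frac12$,
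$$tH+\psi(t)-\sum_e\psi(tp_e)\ \ge\ 2(1-\log2)\,tH.$$
\end{lemma}

\begin{proof}
We have $\psi(x)=x-\sum_{k\ge2}\frac{x^k}{k(k-1)}$, and
$$1-\sum_ep_e^k=\sum_ep_e(1-p_e^{k-1})\le(k-1)H.$$
It follows that
$$\sum_e\psi(tp_e)-\psi(t)=\sum_{k\ge2}\frac{t^k}{k(k-1)}\Big(1-\sum_ep_e^k\Big)\le H\big(-\log(1-t)-t\big).$$
The left side of the lemma is therefore at least $H(2t+\log(1-t))$. The function $2t+\log(1-t)$ is concave, vanishes at $0$, and equals $1-\log2$ at $\frac12$. So it is at least $2(1-\log2)t$ on $[0,\frac12]$.
\end{proof}

\begin{proposition}\label{lowerprop}
Every finite directed graph $D$ has a long function $\ell$ with
$$|\ell|\le\Big(1+\frac1{1-\log2}\Big)\log Z(D).$$
\end{proposition}

\begin{proof}
Each closed walk stays within one strongly connected component, and $Z$ is multiplicative over these components. A component without edges can be given length $0$. So we assume that $D$ is strongly connected and has an edge.

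\medskip\noindent\textbf{Step 1: a minimizer and its Markov chain.}
For $\lambda:V\to[0,\infty)$, let $r(\lambda)$ be the Perron eigenvalue of the irreducible matrix $W_\lambda$. It depends smoothly on $\lambda$. Choose $\lambda$ minimizing $|\lambda|$ subject to $r(\lambda)\le1$. A minimizer exists, because the constraint is closed and holds when $\lambda$ is large.

Since $D$ contains a cycle, $r(0)\ge1$. So if $r(\lambda)<1$, then $\lambda\neq0$, and we could scale $\lambda$ down. Hence $r(\lambda)=1$.

Let $h'$ and $h$ be positive left and right Perron vectors of $W_\lambda$, normalized so that the numbers $\mu_v=h'_vh_v$ have sum $1$. For an edge $e$ from $u$ to $v$, put
$$p_e=e^{-\lambda(u)}h_v/h_u.$$
These are the transition probabilities of a Markov chain that moves along the edges of $D$, and $\mu$ is its stationary distribution. The factors of $h$ cancel along a closed walk $\gamma$. So the chain, started at $s(\gamma)$, begins by following $\gamma$ with probability $e^{-\lambda(\gamma)}$. Distinct excursions at a vertex are disjoint events, and therefore $\lambda$ satisfies (L2).

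The first variation of a simple eigenvalue gives $\partial r/\partial\lambda(v)=-\mu_v$ at $\lambda$. Suppose that $\lambda(v)>0$ and $\mu_w>\mu_v$ for some $w$. Moving a little length from $v$ to $w$ would make $r<1$ without changing $|\lambda|$. We could then scale down, contradicting minimality. So the numbers $y_v=\mu_v/\max_w\mu_w$ satisfy
$$0<y_v\le1,\qquad\text{and}\qquad y_v=1\ \text{ whenever }\lambda(v)>0.$$

Let $H_v$ be the entropy of the probabilities $p_e$ on the edges leaving $v$. By stationarity, the terms involving $\log h$ cancel in the following sum:
\begin{equation}\label{entropy}
\sum_vy_vH_v=\sum_{e:u\to v}y_up_e\big(\lambda(u)+\log h_u-\log h_v\big)=\sum_uy_u\lambda(u)=|\lambda|.
\end{equation}

\medskip\noindent\textbf{Step 2: bounding $|\lambda|$.}
Put $t_v=y_v/2$. Give the diagonal edge of $G_D$ at $v$ the weight $1-t_v$. Give the edge corresponding to $e:u\to v$ the weight $t_up_e$. The weights have sum $1$ at each row vertex, and by stationarity also at each column vertex.

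On the right side of \eqref{bethe}, the diagonal edge at $v$ contributes $\psi(t_v)+t_v\log t_v$. The other edges at row $v$ contribute $t_vH_v-t_v\log t_v-\sum_e\psi(t_vp_e)$, where $e$ runs over the edges leaving $v$. By Lemma \ref{local} and \eqref{entropy},
\begin{equation}\label{lam}
\log Z(D)\ge\sum_v\Big(t_vH_v+\psi(t_v)-\sum_e\psi(t_vp_e)\Big)\ge(1-\log2)\,|\lambda|.
\end{equation}

\medskip\noindent\textbf{Step 3: short cycles.}
Call a cycle $\gamma$ \textbf{short} if $\lambda(\gamma)<\log2$, that is, if $e^{-\lambda(\gamma)}>\frac12$. Two distinct cycles through a vertex $v$ give distinct excursions at $v$, so by (L2) they cannot both be short. The short cycles are therefore vertex-disjoint. If there are $\nu$ of them, then each of their $2^\nu$ subcollections is counted by $Z(D)$. Hence $\nu\log2\le\log Z(D)$.

Define $\ell$ by adding $\log2$ to $\lambda$ at one vertex of each short cycle. Every cycle now has length at least $\log2$. Every closed walk contains the edges of a cycle, so (L1) holds. Condition (L2) persists because $\ell\ge\lambda$. Finally $|\ell|=|\lambda|+\nu\log2$, and \eqref{lam} gives the stated bound.
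\end{proof}

\section{Proof of Theorem \ref{det}}

\begin{proof}[Proof of Theorem \ref{det}]
Suppose first that $\per(m)=0$. By the Frobenius--K\"onig theorem, there are $s$ columns of $A$ whose nonzero entries lie in fewer than $s$ rows. Comparing von Neumann dimensions shows that $A$ has a nonzero kernel. So $\Delta(A)=0$.

Otherwise, permute the columns so that $m_{ii}\ge1$ for all $i$. Choose one of the unitary summands of $A_{ii}$, and multiply row $i$ on the left by its inverse. These operations do not change $\Delta(A)$ or $\per(m)$. We now have $A=1+B$, where $B_{ij}$ is a sum of $a_{ij}=m_{ij}-\delta_{ij}$ unitaries. Let $D$ be the directed graph with adjacency matrix $a$, so that $Z(D)=\per(m)$. For the long function $\ell$ of Proposition \ref{lowerprop}, Proposition \ref{upperprop} gives
$$\log\Delta(A)\le2|\ell|\le\kappa\log\per(m).\qedhere$$
\end{proof}

\chapter{Heegaard diagrams and volume}

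In this chapter, we deduce the topological results. The computation of $L^2$-torsion from a square Fox matrix is standard; compare \cite[\S4.3]{Luck} and \cite{DFL}. In the closed case we must delete a row and a column, and Lemma \ref{point} allows us to do so at an intersection point of the diagram. This is what relates the resulting minor to generators.

\section{$L^2$-torsion}

Let $\pi$ be a group. We let matrices over $\Z[\pi]$ act on sums of copies of $\ell^2(\pi)$. They are then matrices over the group von Neumann algebra, in which each element $\pm\gamma$, for $\gamma\in\pi$, is unitary.

We call a finite, based, free $\Z[\pi]$-chain complex $C$ \textbf{$L^2$-regular} if $\ell^2(\pi)\otimes C$ has vanishing reduced homology and is of determinant class. Such a complex has an $L^2$-torsion $\rho^{(2)}(C)\in\mathbb R$. We use the following facts from \cite[Chapter 3]{Luck}.
\begin{enumerate}
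\item[(T1)] A complex consisting of a single square matrix $A:C_k\to C_{k-1}$ is $L^2$-regular exactly when $\Delta(A)>0$. In that case $\rho^{(2)}=(-1)^{k+1}\log\Delta(A)$.
\item[(T2)] Let $C'\subset C$ be a subcomplex spanned by part of the basis. If two of $C'$, $C$, $C/C'$ are $L^2$-regular, then so is the third, and $\rho^{(2)}(C)=\rho^{(2)}(C')+\rho^{(2)}(C/C')$.
\item[(T3)] If $\gamma\in\pi$ has infinite order, then $\Delta(\gamma-1)=1$.
\end{enumerate}

In view of geometrization, the theorem of L\"uck and Schick takes the following form.

\begin{theorem}[L\"uck--Schick \cite{LS}; see {\cite[Theorem 4.3]{Luck}}]\label{ls}
Let $X$ be a compact, oriented, irreducible 3-manifold with infinite fundamental group, whose boundary is empty or a union of incompressible tori. Then the cellular chain complex of the universal cover $\widetilde X$ is $L^2$-regular, and its $L^2$-torsion is $-\vol(X)/6\pi$.
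\end{theorem}

The torsion is a simple homotopy invariant, so we may compute it from the cell complex obtained by collapsing the handles of a handle decomposition to their cores.

\section{Proofs of Theorems \ref{closed} and \ref{links}}

We begin with links, for which no row or column needs to be deleted.

\begin{proof}[Proof of Theorem \ref{links}]
Suppose that $\HH$ has $2k$ basepoints and $n$ curves of each kind. Removing disks around the basepoints gives a sutured Heegaard diagram for $X$ with $2k$ meridional sutures. Thus $X$ is built from $R\times[0,1]$, where $R\subset\partial X$ is a union of $k$ meridional annuli, by attaching $n$ 1-handles with belt circles $\alpha_i$, and then $n$ 2-handles along the $\beta_j$.

Let $\pi=\pi_1(X)$, and let $C$ be the chain complex of $\widetilde X$. The subcomplex $C'$ lying over $R$ is a sum of $k$ complexes given by $1\times1$ matrices $\gamma-1$, where each $\gamma$ is a meridian. Meridians have infinite order because $\partial X$ is incompressible. So $C'$ is $L^2$-regular with torsion $0$, by (T1)--(T3).

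The quotient $C/C'$ is a single $n\times n$ matrix $A$ from degree $2$ to degree $1$. Its $(i,j)$ entry has one term $\pm\gamma$, with $\gamma\in\pi$, for each point of $\alpha_i\cap\beta_j$. By (T1), (T2) and Theorem \ref{ls},
\begin{equation}\label{fox}
\Delta(A)=e^{\vol(X)/6\pi}.
\end{equation}
Theorem \ref{det} gives $\Delta(A)\le|\Gen(\HH)|^\kappa$. Since $6\pi\kappa<161$, the theorem follows.
\end{proof}

Now let $\HH$ be a genus $g$ diagram for a closed manifold $Y$, and put $\pi=\pi_1(Y)$. The diagram gives a handle decomposition with one 0-handle, $g$ 1-handles, $g$ 2-handles and one 3-handle. Let $a_i\in\pi$ be the class of the loop through the $i$th 1-handle. Turning the decomposition upside down, let $b_j\in\pi$ be the class of the loop through the 1-handle dual to the $j$th 2-handle. The element $b_j$ is defined up to conjugation and inversion.

\begin{lemma}\label{point}
If $Y$ is aspherical, then there are indices $i$ and $j$ with $\alpha_i\cap\beta_j\neq\emptyset$, $a_i\ne1$ and $b_j\ne1$.
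\end{lemma}

\begin{proof}
Suppose not. Then a 2-handle with $b_j\neq1$ runs only over 1-handles with $a_i=1$. We can therefore form a connected submanifold $Y_1$ from the 0-handle, the 1-handles with $a_i=1$, and the 2-handles with $b_j\ne1$. Its fundamental group is generated by loops through these 1-handles, so it has trivial image in $\pi$.

Let $Y_2$ be the union of the remaining handles. Seen upside down, it consists of one 0-handle, the 1-handles dual to the 2-handles with $b_j=1$, and some 2-handles. So $Y_2$ is connected, and $\pi_1(Y_2)$ also has trivial image in $\pi$.

Let $\Gamma$ be the graph with two vertices, joined by one edge for each component of the surface $Y_1\cap Y_2$. By van Kampen's theorem, $\pi_1(\Gamma)$ is the quotient of $\pi$ by the normal closure of the images of $\pi_1(Y_1)$ and $\pi_1(Y_2)$. Hence $\pi\cong\pi_1(\Gamma)$ is free. This is impossible, because $H_3(\pi;\Z)=H_3(Y;\Z)\cong\Z$.
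\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
If $\pi$ is finite, then $\vol(Y)=0$ and $|\Gen(\HH)|\ge|H_1(Y;\Z)|\ge1$, so we are done. Otherwise $Y$ is aspherical and $\pi$ is torsion-free. Choose $i$ and $j$ as in Lemma \ref{point}, and choose a point $x\in\alpha_i\cap\beta_j$. Both $a_i$ and $b_j$ have infinite order.

Let $C$ be the chain complex of $\widetilde Y$. Let $C'$ be the subcomplex spanned by the 0-cell and the $i$th 1-cell. Let $C''$ be the subcomplex spanned by all cells except the 3-cell and the $j$th 2-cell. Then $C'\subset C''\subset C$, and the three layers are as follows.
\begin{enumerate}
\item $C'$ is given by the $1\times1$ matrix $a_i-1$.
\item $C''/C'$ is given by a $(g-1)\times(g-1)$ matrix $A$, from degree $2$ to degree $1$. Its $(k,l)$ entry, for $k\ne i$ and $l\ne j$, has one term $\pm\gamma$ for each point of $\alpha_k\cap\beta_l$.
\item $C/C''$ is given by the $1\times1$ matrix $\pm\gamma(b-1)$, where $\gamma\in\pi$ and $b$ is conjugate to $b_j^{\pm1}$. Indeed, the 3-cell is incident to the two sides of the $j$th 2-cell, and the two incidences differ by the dual loop.
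\end{enumerate}
The first and third layers are $L^2$-regular with torsion $0$, by (T1) and (T3). By (T1), (T2) and Theorem \ref{ls}, we conclude that $\Delta(A)=e^{\vol(Y)/6\pi}$.

The permanent of $(|\alpha_k\cap\beta_l|)_{k\ne i,\,l\ne j}$ is the number of generators that contain $x$, so it is at most $|\Gen(\HH)|$. Theorem \ref{det} now gives $e^{\vol(Y)/6\pi}\le|\Gen(\HH)|^\kappa$.
\end{proof}

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{thick}]
The lower bound is Theorem \ref{closed}. For the upper bound, the argument of J{\o}rgensen and Thurston \cite[\S5.11]{Thurston} gives a triangulation of $Y$ with $t\le C_0(\epsilon)\vol(Y)$ tetrahedra. Choose maximal trees in the 1-skeleton and in the dual 1-skeleton. The edges outside the first tree serve as 1-handles. The $t+1$ triangles not crossed by the second tree serve as 2-handles. In the resulting Heegaard diagram, each of the $t+1$ $\beta$ curves meets the $\alpha$ curves at most three times. Hence $M(Y)\le3^{t+1}\le9^t$.
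\end{proof}

The genus bound in Corollary \ref{strong} is elementary. It extends the argument for $M(Y)=1$ in \cite{LL}.

\begin{lemma}\label{genus}
If a diagram $\HH$ for $Y$ has $N\ge1$ generators, then the Heegaard genus of $Y$ is at most $\log_2N$.
\end{lemma}

\begin{proof}
We choose intersection points $x_1,x_2,\dots$ one at a time. Suppose that more than one generator contains all the points chosen so far. Two such generators differ on some $\alpha$ curve. So some point of that curve lies in at least one, and at most half, of these generators, and we choose it next. After $k\le\log_2N$ steps, exactly one generator contains $x_1,\dots,x_k$.

Number the curves so that $x_r\in\alpha_r\cap\beta_r$ for $r\le k$. The intersection graph of the remaining curves has a unique perfect matching, and hence no alternating cycle. We may therefore number them so that $|\alpha_j\cap\beta_j|=1$ for $j>k$, and $\alpha_i\cap\beta_j=\emptyset$ for $i>j>k$.

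Now cancel the $j$th 1-handle against the $j$th 2-handle, for $j=k+1,\dots,g$ in order. At its turn, the $j$th 2-handle runs once over the $j$th 1-handle, and otherwise only over the first $k$ 1-handles. The cancellation thus creates new intersections only with $\alpha_1,\dots,\alpha_k$, and the process can continue. It ends with a Heegaard splitting of genus $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{strong}]
Apply Theorem \ref{closed} and Lemma \ref{genus} to a diagram with exactly $|H_1(Y;\Z)|$ generators.
\end{proof}

\begin{proof}[Proof of Corollary \ref{oneone}]
The statement is trivial for the unknot, so assume that $K$ is nontrivial. Take a genus one doubly pointed diagram for $K$, and remove by isotopy all bigons that contain no basepoint. The differential then vanishes, so $|\alpha\cap\beta|=\rank\HFK(K)$; see \cite{GMM}. The matrix $A$ in \eqref{fox} is a single sum of $|\alpha\cap\beta|$ unitaries. By (D2),
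$$e^{\vol(S^3\smallsetminus K)/6\pi}=\Delta(A)\le\|A\|\le\rank\HFK(K).\qedhere$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{Brown} L. G. Brown. Lidskii's theorem in the type II case. In \emph{Geometric methods in operator algebras (Kyoto, 1983)}, Pitman Res. Notes Math. Ser. 123, 1--35, 1986.

\bibitem{CKP} A. Champanerkar, I. Kofman and J. Purcell. Geometrically and diagrammatically maximal knots. \emph{J. London Math. Soc.} 94 (2016), 883--908.

\bibitem{Cooper} D. Cooper. The volume of a closed hyperbolic 3-manifold is bounded by $\pi$ times the length of any presentation of its fundamental group. \emph{Proc. Amer. Math. Soc.} 127 (1999), 941--942.

\bibitem{DFL} J. Dubois, S. Friedl and W. L\"uck. The $L^2$-Alexander torsion of 3-manifolds. \emph{J. Topol.} 9 (2016), 889--926.

\bibitem{FK} B. Fuglede and R. V. Kadison. Determinant theory in finite factors. \emph{Ann. of Math.} 55 (1952), 520--530.

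\bibitem{GMM} H. Goda, H. Matsuda and T. Morifuji. Knot Floer homology of $(1,1)$-knots. \emph{Geom. Dedicata} 112 (2005), 197--214.

\bibitem{Greene} J. E. Greene. A spanning tree model for the Heegaard Floer homology of a branched double-cover. \emph{J. Topol.} 6 (2013), 525--567.

\bibitem{GL} J. E. Greene and A. S. Levine. Strong Heegaard diagrams and strong L-spaces. \emph{Algebr. Geom. Topol.} 16 (2016), 3167--3208.

\bibitem{Gur} L. Gurvits. Unleashing the power of Schrijver's permanental inequality with the help of the Bethe approximation. Preprint, 2011. See also L. Gurvits and A. Samorodnitsky, Bounds on the permanent and some applications, \emph{Proc. 55th IEEE FOCS} (2014).

\bibitem{LL} A. S. Levine and S. Lewallen. Strong L-spaces and left-orderability. \emph{Math. Res. Lett.} 19 (2012), 1237--1244.

\bibitem{Lew} S. Lewallen. \emph{Floerg\r{a}sbord}. Ph.D. thesis, Princeton University, 2014.

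\bibitem{LinLip} F. Lin and M. Lipnowski. The Seiberg--Witten equations and the length spectrum of hyperbolic three-manifolds. \emph{J. Amer. Math. Soc.} 35 (2022), 233--293.

\bibitem{Liu} Y. Liu. Entropy versus volume via Heegaard diagrams. Preprint, 2023.

\bibitem{Luck} W. L\"uck. \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}. Springer, 2002.

\bibitem{LS} W. L\"uck and T. Schick. $L^2$-torsion of hyperbolic manifolds of finite volume. \emph{Geom. Funct. Anal.} 9 (1999), 518--567.

\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o. Holomorphic disks and three-manifold invariants: properties and applications. \emph{Ann. of Math.} 159 (2004), 1159--1245.

\bibitem{Sch} A. Schrijver. Counting 1-factors in regular bipartite graphs. \emph{J. Combin. Theory Ser. B} 72 (1998), 122--135.

\bibitem{Sto} A. Stoimenow. Graphs, determinants of knots and hyperbolic volume. \emph{Pacific J. Math.} 232 (2007), 423--451.

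\bibitem{Thurston} W. P. Thurston. \emph{The geometry and topology of three-manifolds}. Lecture notes, Princeton University, 1979.

\end{thebibliography}

\end{document}
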